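\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\bphi}{\boldsymbol{\phi}}
\newcommand{\beps}{\boldsymbol{\varepsilon}}
\newcommand{\bw}{\mathbf w}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\px}{\partial_x}
\newcommand{\pt}{\partial_t}
\newcommand{\ein}{e_{\rm in}}
\newcommand{\eout}{e_{\rm out}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Yang-Mills soliton resolution]{Soliton resolution for the Yang-Mills field in an extremal Reissner-Nordstr\"om black hole}
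\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spherically symmetric, purely magnetic Yang-Mills field outside an extremal Reissner-Nordstr\"om black hole. We prove that every finite energy solution is global and converges to a single static solution, as predicted by Bizo\'n and Kahl. Convergence was known, by work of Acevedo and Mu\~noz, for solutions that stay close to the first kink for all times. We also classify the static solutions, and show that the data attracted by the kink with $n$ zeros form a manifold of codimension exactly $n$. Generic solutions converge to a vacuum. The main step is a Liouville theorem for nonradiative solutions of arbitrary size.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting}
The exterior of an extremal Reissner-Nordstr\"om black hole is conformal to the spacetime with metric
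\[
-dt^2+\cosh^4\left(\frac y2\right)\left(dy^2+d\omega_{\mathbb S^2}^2\right),\qquad (t,y)\in\R^2,
\]
which has two asymptotically flat ends. Bizo\'n and Kahl \cite{BK} reduced the $SU(2)$ Yang-Mills equations on this background, for spherically symmetric and purely magnetic fields, to one scalar equation. We use the normalization of Acevedo and Mu\~noz \cite{AM}. Let
\[
Q(y)=\frac32\sech^2\left(\frac y2\right),\qquad H(y)=\tanh\left(\frac y2\right),\qquad x=\frac13(\sinh y+y),
\]
and put $q(x)=Q(y)$, $h(x)=H(y)$. These functions are called $\widetilde Q$ and $\widetilde H$ in \cite{AM}. The equation is
\begin{equation}\label{YM}
\pt^2\phi-\px^2\phi+q^2f(\phi)=0,\qquad f(\phi)=\phi^3-\phi,
\end{equation}
and $q(x)\sim|x|^{-1}$ at infinity. With $\bphi=(\phi,\pt\phi)$ and $U(\phi)=\frac14(1-\phi^2)^2$, the conserved energy is
\[
E[\bphi]=\int_\R e\,dx,\qquad e=\frac12(\pt\phi)^2+\frac12(\px\phi)^2+q^2U(\phi).
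\]
Since $q\in L^2$, the pairs of finite energy form a Banach space $\E$, with norm
\[
\|(\phi_1,\phi_2)\|_\E=\|\px\phi_1\|_{L^2}+\|q^{1/2}\phi_1\|_{L^4}+\|\phi_2\|_{L^2}.
\]
It embeds in $\cH:=H_0\times L^2$, where $\|w\|_{H_0}^2=\|\px w\|_{L^2}^2+\|qw\|_{L^2}^2$.

\subsection{Kinks}
Let $\cS$ be the set of finite energy solutions of the static equation $W''=q^2f(W)$. It contains the vacua $\pm W_0=\pm1$, the magnetic monopole $0$, and the kinks $\pm W_1=\pm h$. Bizo\'n and Kahl found, for each $n$, a solution $W_n$ with $n$ zeros. They showed that the linearized operator
\[
L_W=-\px^2+q^2(3W^2-1)
\]
has at least $n$ negative eigenvalues at $W=W_n$. That there are exactly $n$ was observed numerically, and left open for $n\ge2$. On the basis of the radiative loss of energy and of simulations, they predicted that all finite energy solutions settle down to static ones. The corresponding soliton resolution conjecture is also raised in \cite[Section 1.5]{AM}.

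The closest rigorous result is \cite[Theorem 1.1]{AM}. It gives a $\delta>0$ such that any global finite energy solution with
\begin{equation}\label{AMhyp}
\sup_{t\ge0}\|\bphi(t)-(W_1,0)\|_\cH<\delta
\end{equation}
converges to $(W_1,0)$ in $(H^1\times L^2)(I)$, for each bounded interval $I$. Moreover, \cite[Theorem 1.2]{AM} describes these solutions by a local Lipschitz manifold of codimension one.

\subsection{Main results}
Our first theorem removes hypothesis \eqref{AMhyp}. We write $\partial=(\pt,\px)$.

\begin{theorem}\label{th:main}
For any $\bphi(0)\in\E$ the solution of \eqref{YM} is global. There exist $W\in\cS$ and a solution $\phi_L$ of $\pt^2\phi_L=\px^2\phi_L$, with $\partial\phi_L(0)\in L^2$, such that the following hold as $t\to+\infty$.
\begin{enumerate}
\item[(i)] For every $\lambda\in(0,1)$,
\[
\int_{|x|<\lambda t}|\partial(\phi-W)|^2\,dx+\int_\R q^2\left(|\phi-W|^2+|\phi-W|^4\right)dx\longrightarrow0.
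\]
\item[(ii)] For every $\sigma\in(2,\infty]$,
\begin{equation}\label{resolution}
\|\partial(\phi-W-\phi_L)(t)\|_{L^\sigma(\R)}\longrightarrow0.
\end{equation}
\item[(iii)] The convergence \eqref{resolution} also holds for $\sigma=2$ if
\begin{equation}\label{tail}
\int_{|x|>R}e(0,x)\,dx=o(R^{-1/2})\quad\text{as }R\to\infty.
\end{equation}
\end{enumerate}
\end{theorem}

The second theorem lists the possible final states and settles the eigenvalue count.

\begin{theorem}\label{th:static}
For each $n\ge0$ there is exactly one $W_n\in\cS$ with $n$ zeros and $W_n(+\infty)=1$. It has the parity of $n$, and $W_n\to0$ locally uniformly as $n\to\infty$. One has
\[
\cS=\{0\}\cup\{\pm W_n:n\ge0\}.
\]
The operator $L_{W_n}$ has exactly $n$ negative eigenvalues. Its quadratic form is positive on every nonzero $w\in H_0$ that is $L^2$-orthogonal to the corresponding eigenfunctions.
\end{theorem}

In particular $\delta_*:=\inf\{\|W-W_1\|_{H_0}:W\in\cS,\ W\ne W_1\}$ is positive. By Theorem \ref{th:main}(i), condition \eqref{AMhyp} may therefore be replaced by
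\[
\liminf_{t\to\infty}\|\bphi(t)-(W_1,0)\|_\cH<\delta_*,
\]
and the static solutions show that no larger constant is possible.

Finally, let $\cB(W)\subset\E$ be the set of data whose final state is $W$. By Theorem \ref{th:main} these sets form a partition of $\E$.

\begin{theorem}\label{th:manifold}
The following hold in the topology of $\E$.
\begin{enumerate}
\item[(i)] For each $n\ge0$, $\cB(W_n)$ and $\cB(-W_n)$ are embedded Lipschitz submanifolds of codimension $n$. For every $N$, the set $\cB(0)$ is contained, near each of its points, in a Lipschitz submanifold of codimension $N$.
\item[(ii)] The set $\cB(1)\cup\cB(-1)$ is open and dense. Among odd data, those with final state $\pm W_1$ form an open and dense set.
\item[(iii)] The convergence \eqref{resolution} holds with $\sigma=2$ for a dense $G_\delta$ set of data.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not know whether \eqref{resolution} holds with $\sigma=2$ for all data in $\E$. What is not excluded is that, for nongeneric data violating \eqref{tail}, some energy travels with speed tending to one while falling arbitrarily far behind the light cone. Shen met the same obstruction, with the same exponent $\frac12$, for the radial defocusing cubic wave equation in three dimensions \cite{Shen1,Shen2}. Convergence to $W$ is not affected by this question.
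\end{remark}

\subsection{Main difficulties}
We show that the limits of $\phi(t_k+\cdot)$, $t_k\to\infty$, neither emit nor receive radiation, and then that such solutions are static. This scheme is familiar from the channels of energy method \cite{DKM,KLS,Rod}; see also \cite{BCM}. Three obstacles are specific to \eqref{YM}.

\medskip
\emph{The far field is not small.} At infinity the equation is asymptotically scale invariant, and a transition from $1$ to $-1$ at distance $R$ costs an energy of order $1/R$ only. A finite energy field may have no limit at infinity, and may be unbounded. Hence small data theory does not apply in exterior regions. In its place we prove a virial estimate for the incoming energy, which gives scale invariant bounds on the limit solutions.

\medskip
\emph{Self-similar behavior at infinity.} These bounds still allow a nonradiative solution to look like $g(t/x)$ for large $x$. A second virial identity, in which $x$ is the evolution variable, shows that nothing else can occur. We then use that the solution is bounded for all times, and not only outside a light cone, to prove that $g$ is $0$, $1$ or $-1$.

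\medskip
\emph{A neutral mode.} Near a vacuum the limiting linear equation is $\pt^2w-\px^2w+2x^{-2}w=0$. It has the nonradiative solution $t/x$, which is scale invariant and not static. The linearized equation therefore cannot give rigidity. The nonlinearity does: $q+q^2-\frac32\px\psi$ turns out to be a strict supersolution of the equation satisfied by $\pt\psi$, whenever the nonradiative solution $\psi$ is close to $1$ and $x$ is large.

\subsection{Related literature}
Global regularity of Yang-Mills fields on globally hyperbolic four-dimensional spacetimes is due to Chru\'sciel and Shatah \cite{CS}. For the Schwarzschild exterior, see \cite{BRZ} for numerics, \cite{GH} for decay at small energy, and \cite{HH} for the instability of static solutions. For one-dimensional waves with a nonlinearity of compact support in space, attraction to static states was proved by Komech \cite{Kom}. Soliton resolution is known for equivariant wave maps outside a ball \cite{KLS} and on a wormhole \cite{Rod}, where finite energy does imply smallness at infinity.

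Theorem \ref{th:manifold} is modeled on the work of Jia, Liu, Schlag and Xu \cite{JLSX} on the critical wave equation with a potential. From there we take the principle that a solution which leaves an unstable state radiates too much to come back. The splitting into incoming and outgoing energy, the construction of the radiation field, and the layer of width $t^{1/2}$ used for Theorem \ref{th:main}(iii) are adapted from Shen \cite{Shen1,Shen2,Shen3}. Our virial weights are truncations of the $r^2$ weight of Dafermos and Rodnianski \cite{DR}.

\subsection*{Organization of this paper}
Section \ref{s:prelim} treats the Cauchy problem and the radiation fields. The virial estimates are in Section \ref{s:virial}, and the Liouville theorem is in Section \ref{s:rigid}. Theorems \ref{th:main} and \ref{th:manifold} are proved in Sections \ref{s:main} and \ref{s:manifold}. Section \ref{s:static} proves Theorem \ref{th:static}, and does not depend on Sections \ref{s:virial}--\ref{s:manifold}.

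\section{Preliminaries}\label{s:prelim}

\emph{Notation.} Constants in estimates on solutions may depend on an upper bound $E_0$ for the energy. For a function $w$ of $x$ alone, $E[w]$ means $E[(w,0)]$.

\subsection{The coefficients}
Put $r=1/q$. From $dy/dx=q$ one computes, as in \cite[Section 2]{AM},
\begin{equation}\label{coef}
\begin{gathered}
r'=h,\qquad q'=-q^2h,\qquad h'=\tfrac13q^2,\qquad h^2=1-\tfrac23q,\\
q''=2q^3-\tfrac53q^4,\qquad (q^2)''=6q^4-\tfrac{14}3q^5.
\end{gathered}
\end{equation}
Thus $|x|q\to1$ at infinity and $|q^{(k)}|\lesssim q^{k+1}$. We have $r(0)=\frac23$, and $h=\frac12$ at $x=\frac13(\frac43+\log3)<1$. Since also $(r-xh)'=-\frac13xq^2$, we obtain for $x\ge1$
\begin{equation}\label{coef2}
h\ge\tfrac12,\qquad \tfrac x2\le r\le x+\tfrac23,\qquad 0\le1-h\le\tfrac23q,\qquad |r-xh|\lesssim1+\log x.
\end{equation}
Hardy's inequality and the bound $|w(x)|\le|w(0)|+|x|^{1/2}\|w'\|_{L^2}$ give
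\begin{equation}\label{embed}
\|q^{1/2}w\|_{L^\infty}\lesssim\|w\|_{H_0}\simeq\|w'\|_{L^2}+|w(0)|.
\end{equation}
Smooth compactly supported functions are dense in $H_0$ and in $\E$, because a cutoff at scale $R$ has derivative $O(q)$.

\subsection{Global well-posedness}
We will often use the distance
\[
d(w_1,w_2)=\|q^{1/2}(w_1-w_2)\|_{L^\infty}.
\]

\begin{lemma}\label{l:gwp}
Equation \eqref{YM} defines a global flow on $\E$ which conserves the energy. The solution map is Lipschitz on bounded sets, uniformly on bounded time intervals. Solutions with energy at most $E_0$ satisfy $|\phi|\lesssim r^{1/3}$ and are uniformly $\frac12$-H\"older on $\R^2$. The set $\{w:E[w]\le E_0\}$ is compact for $d$, and on it convergence for $d$ is equivalent to locally uniform convergence.
\end{lemma}

\begin{proof}
A free wave $w$ with $\partial w(0)\in L^2$ satisfies $w-w(0)\in C(\R;H^1)$, and $\|w(t)-w(0)\|_{H^1}\lesssim(1+|t|)\|\partial w(0)\|_{L^2}$. So the free group is strongly continuous on $\E$ and on $\cH$. By \eqref{embed}, $\phi\mapsto q^2f(\phi)$ is a continuous polynomial map from $H_0$ to $L^2$. Picard iteration gives local solutions with Lipschitz dependence on the data. Smooth compactly supported data give smooth solutions with compact support in $x$, and these conserve $E$. By density all solutions do. The energy controls the norm of $\E$, so solutions are global.

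There is a point of $[0,1]$ where $U(\phi(t))\lesssim1$, hence $|\phi(t,0)|\lesssim1$. Moreover
\[
\left|\left[\tfrac13\phi^3-\phi\right]_0^x\right|\le r(x)\,\|q(1-\phi^2)\|_{L^2}\|\px\phi\|_{L^2}\lesssim r(x),
\]
so $|\phi|\lesssim r^{1/3}$. The H\"older bound in $x$ follows from $\px\phi\in L^\infty_tL^2_x$. The one in $t$ follows from it and from $\pt\phi\in L^\infty_tL^2_x$, by averaging over a space interval of length $|t-t'|$. The last assertion follows from the Arzel\`a-Ascoli theorem, lower semicontinuity of $E$, and $q^{1/2}r^{1/3}\to0$.
\end{proof}

The energy identities and inequalities below are derived for smooth compactly supported data. They extend by density, in time-integrated form, to all of $\E$.

\subsection{Radiation fields}
Set
\[
p=(\pt-\px)\phi,\qquad m=(\pt+\px)\phi,\qquad G=q^2f(\phi).
\]
Then $(\pt+\px)p=(\pt-\px)m=-G$. From $\pt e=\px(\pt\phi\,\px\phi)$ we get
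\begin{equation}\label{flux}
\frac d{dt}\int_{t-u}^\infty e\,dx=-\left(\tfrac12m^2+q^2U(\phi)\right)(t,t-u).
\end{equation}
By this identity and its mirror image, the integral of $q^2U(\phi)$ along any null line $\ell$ is at most $E_0$. Since $|f|\lesssim1+U^{3/4}$, H\"older's inequality gives
\begin{equation}\label{ray}
\int_{\ell\cap\{|x|\ge R\}}|G|\,dx\lesssim R^{-1/4},\qquad R\ge1.
\end{equation}
We may therefore define
\[
F_+(u)=p(0,-u)-\int_0^\infty G(s,s-u)\,ds,\qquad F_-(u)=m(0,u)-\int_0^\infty G(s,u-s)\,ds.
\]
Integration along characteristics yields
\begin{align}
p(t,x)&=F_+(t-x)+\int_0^\infty G(t+s,x+s)\,ds,\label{pF}\\
m(t,x)&=F_-(t+x)+\int_0^\infty G(t+s,x-s)\,ds\label{mF}\\
&=m(0,t+x)-\int_0^tG(t-s,x+s)\,ds.\label{m0}
\end{align}
By \eqref{ray}, $p(t,t-u)\to F_+(u)$ and $m(t,u-t)\to F_-(u)$ as $t\to\infty$. So $F_\pm\in L^2$ by Fatou's lemma. Also by \eqref{ray}, the maps $\bphi(0)\mapsto F_\pm$ are continuous from $\E$ to $L^2_{\rm loc}$. The free wave of Theorem \ref{th:main} is
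\begin{equation}\label{phiL}
\phi_L(t,x)=\frac12\int_0^{t-x}F_++\frac12\int_0^{t+x}F_-.
\end{equation}

\section{Virial estimates at large scale}\label{s:virial}

Split the energy density as $e=\ein+\eout$, where
\[
\ein=\tfrac12\left(e+\sgn(x)\,\pt\phi\,\px\phi\right).
\]
For $x>0$ this reads $\ein=\frac14m^2+\frac12q^2U$ and $\eout=\frac14p^2+\frac12q^2U$. For $x<0$, $m$ and $p$ are exchanged. Let $a(t,x)\ge0$ be bounded and Lipschitz, and let $x_0\ge0$. We use $(\pt-\px)m^2=-2q^2(\pt+\px)U$, integrate by parts, and drop the boundary term $-\frac14am^2$. The result is
\begin{equation}\label{virial}
\frac d{dt}\int_{x_0}^\infty a\,\ein\le\int_{x_0}^\infty\left(\frac{m^2}4(\pt-\px)a+\frac U2(\pt+\px)(aq^2)\right)+\frac12(aq^2U)(t,x_0).
\end{equation}

\subsection{A scale invariant bound}
Define
\[
\Theta(\tau)=\int_\R\min\left(1,\frac{r^2}{\tau^2}\right)e(0,x)\,dx.
\]
Then $\Theta(\tau)\to0$ as $\tau\to\infty$, uniformly for data in a compact subset of $\E$.

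\begin{proposition}\label{p:in}
For all $t\ge0$ and $R\ge1$,
\begin{equation}\label{in}
\int_{|x|\ge R}\ein(t,x)\,dx\le\frac CR+16\,\Theta(t+R).
\end{equation}
\end{proposition}

\begin{proof}
Fix $t_0\ge0$. For $0\le t\le t_0$ and $x\ge x_0=1$ take
\[
a=\min\left(1,\frac{r^2}{b^2}\right),\qquad b=\frac14(x-t+t_0+R).
\]
Since $aq^2=\min(q^2,b^{-2})$ and $(\pt+\px)b=0$, we have $(\pt+\px)(aq^2)\le0$. Where $r<b$, \eqref{coef2} gives
\[
(\pt-\px)\frac rb=\frac1b\left(\frac r{2b}-h\right)\le0.
\]
So the integral on the right of \eqref{virial} is nonpositive. As $\phi(t,1)$ is bounded, the boundary term is at most $C(t_0-t+R)^{-2}$, and its integral over $[0,t_0]$ is at most $C/R$. At $t=t_0$ and for $x\ge R$ we have $b\le x/2\le r$, so $a=1$. At $t=0$ we have $a\le16\min(1,r^2/(t_0+R)^2)$. Adding the mirror estimate for $x\le-1$ proves \eqref{in} at time $t_0$.
\end{proof}

\subsection{A Lyapunov functional}
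The next result is used only for Theorem \ref{th:manifold}. Let $\chi(z)$ equal $1$ on $[0,\frac14]$, $2-4z$ on $[\frac14,\frac12]$, and $0$ for $z\ge\frac12$. Let $C_0$ be a bound for $U(\phi(t,0))$ that depends only on $E_0$. For $t\ge4$ put
\[
\Lambda(t)=\int\chi\left(\frac{|x|}t\right)e\,dx+192\int\min\left(1,\frac{r^2}{t^2}\right)\ein\,dx+\frac{C_0}t.
\]

\begin{proposition}\label{p:lyap}
The function $\Lambda$ is nonincreasing, and for $T\ge4$
\begin{equation}\label{lyap}
\frac14\int_T^\infty\left(|F_+(u)|-Cu^{-1/4}\right)_+^2du\le\Lambda(T)-\lim_{t\to\infty}\Lambda(t).
\end{equation}
\end{proposition}

\begin{proof}
Write $z=|x|/t$ and $\Omega=\{x:\frac14<z<\frac12\}$. The local energy law gives
\[
\frac d{dt}\int\chi(z)e=\frac4t\int_\Omega\big((1+z)\ein-(1-z)\eout\big)\le\frac6t\int_\Omega\ein-\frac1t\int_{t/4}^{t/2}(1-z)p^2\,dx.
\]
Next take $a=\min(1,r^2/t^2)$ and $x_0=0$ in \eqref{virial} and in its mirror image. For $x>0$ and $r<t$ we have $(\pt-\px)a\le-2a/t$ and $(\pt+\px)(aq^2)=-2aq^2/t$. For $r>t$ both quantities are nonpositive. On $\Omega$, \eqref{coef2} gives $t/8\le r<t$. Hence
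\[
\frac d{dt}\int a\,\ein\le-\frac1{32t}\int_\Omega\ein+\frac{C_0}{t^2},
\qquad\text{and so}\qquad
\Lambda'\le-\frac1t\int_{t/4}^{t/2}(1-z)p^2\,dx.
\]
In the variables $u=t-x$ and $z$ one has $t^{-1}(1-z)\,dx\,dt=du\,dz$. In the region of integration $x\ge u/3$, so $|p-F_+(u)|\le Cu^{-1/4}$ by \eqref{ray} and \eqref{pF}. Integrating over $u>T$ and $\frac14<z<\frac12$ gives \eqref{lyap}.
\end{proof}

\section{The limit problem and a second virial identity}\label{s:rigid}

This section is devoted to the following Liouville theorem. Its hypotheses concern only the end $x\to+\infty$.

\begin{proposition}\label{p:liouville}
Let $\psi\in C^1(\R^2)$ and $G=q^2f(\psi)$. Assume that for all $(t,x)\in\R^2$
\begin{equation}\label{NR}
(\pt\mp\px)\psi(t,x)=\pm\int_0^\infty G(t\pm s,x+s)\,ds,
\end{equation}
with absolutely convergent integrals. Assume also that
\begin{equation}\label{pot}
\int_R^\infty q^2U(\psi(t,x))\,dx\le\frac CR\qquad\text{for all }t\in\R,\ R\ge1.
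\end{equation}
Then $\pt\psi\equiv0$.
\end{proposition}

Note that \eqref{NR} implies \eqref{YM}, and that the hypotheses are invariant under $t\mapsto-t$.

\subsection{Pointwise bounds}

\begin{lemma}\label{l:symbol}
The function $\psi$ is smooth for $x>1$. There it satisfies $|\partial^k\psi|\le C_kx^{-k}$ for all $k\ge0$, uniformly in $t$.
\end{lemma}

\begin{proof}
Let $R\ge1$ and $s\ge0$. By $|f|\lesssim1+U^{3/4}$, H\"older's inequality and \eqref{pot}, at any time
\[
\int_{R+s}^{2R+s}|G|\,dx\lesssim\frac R{(R+s)^2}+\frac{R^{1/4}}{(R+s)^{5/4}}.
\]
Integrating in $s$ and using \eqref{NR}, we find $\int_R^{2R}|\px\psi|\,dx\lesssim1$. By \eqref{pot} the mean of $U(\psi)$ over $[R,2R]$ is bounded. So $\psi$ is bounded on $\{x\ge1\}$. If the claim holds up to order $k$, then $|\partial^kG|\lesssim x^{-k-2}$, and differentiating \eqref{NR} $k$ times gives it at order $k+1$.
\end{proof}

\subsection{The virial identity}
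The functional below is associated with scaling. It is a sideways analogue of the Lyapunov functional in similarity variables of Antonini and Merle \cite{AnM}.

\begin{lemma}\label{l:scaling}
For both signs, $\displaystyle\int_2^\infty x\left|\frac d{dx}\psi(\pm x,x)\right|^2dx<\infty$.
\end{lemma}

\begin{proof}
Let $e$ be the energy density of $\psi$. Put $j=\pt\psi\,\px\psi$ and $\tilde e=e-2q^2U$. Then $\px j=\pt e$ and $\px\tilde e=\pt j-(q^2)'U$. With \eqref{coef} this gives
\[
\px(x\tilde e+tj)=\pt(xj+te)-2q^3(r-xh)U.
\]
Define $\mathcal J(x)=\int_{-x}^x(x\tilde e+tj)\,dt$. Since $e+\tilde e\pm2j=(\pt\psi\pm\px\psi)^2$,
\[
\mathcal J'(x)=x\sum_\pm\left|\frac d{dx}\psi(\pm x,x)\right|^2-2q^3(r-xh)\int_{-x}^xU\,dt.
\]
By Lemma \ref{l:symbol}, $\mathcal J$ is bounded. By \eqref{coef2}, the last term is $O(x^{-2}\log x)$ for $x\ge2$, hence integrable.
\end{proof}

\subsection{Self-similar limits}

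\begin{lemma}\label{l:ode}
Let $g\in C^\infty(\R)$ be a bounded solution of
\begin{equation}\label{ss}
\big((1-z^2)g'\big)'+f(g)=0.
\end{equation}
Then $g$ is constant on $[-1,1]$, with value $0$, $1$ or $-1$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{ssint}
(z^2-1)g'(z)=\int_1^zf(g).
\end{equation}
If $g(1)>1$, this shows that $g$ increases on $(1,\infty)$, with $g'(z)\ge f(g(1))/(z+1)$. Then $g$ is unbounded. By the symmetries $g\mapsto-g$ and $z\mapsto-z$ we conclude that $|g(\pm1)|\le1$.

Put $\nu=1-z^2$. Suppose first that $g(z_0)=0$ for some $z_0\in[-1,1]$, say $z_0\ge0$. The function $K=\frac12\nu g'^2+U(g)$ satisfies $K'=zg'^2$ and $K(z_0)\ge\frac14\ge K(1)$. So $g$ is constant on $[z_0,1]$, and $g(1)=0$. Now \eqref{ssint} gives $|g'(z)|\lesssim\sup_{[z,1]}|g|$ for $0\le z<1$. By Gronwall's lemma $g=0$ on $[0,1]$, and then on $[-1,1]$ by uniqueness for \eqref{ss}.

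Suppose now that $g$ has no zero in $[-1,1]$. This case is an instance of a theorem of Bidaut-V\'eron and V\'eron \cite{BVV} on $\mathbb S^2$, and we give the short computation. Let $w=\nu g'$, so that $w'=g-g^3$. Then
\[
\nu g'''-4zg''-2g'=w''=\left(\frac{3w'}g-2\right)g',\qquad\text{hence}\qquad(\nu^2g'')'=\frac{3(w^2)'}{2g}.
\]
Multiplying by $g'$ and integrating by parts on both sides, we get
\[
0=\int_{-1}^1\nu^2\left(g''^2-\frac32g'^2\Big(\frac{g'}g\Big)'\right)=\int_{-1}^1\nu^2\left(\Big(g''-\frac{3g'^2}{4g}\Big)^2+\frac{15}{16}\frac{g'^4}{g^2}\right).
\]
So $g$ is constant on $[-1,1]$, and $f(g)=0$ there.
\end{proof}

\begin{lemma}\label{l:limit}
There is $c\in\{0,1,-1\}$ such that, for every $K\ge0$,
\[
\lim_{x\to\infty}\ \sup_{|t|\le x+K}\big(|\psi(t,x)-c|+x|\partial\psi(t,x)|\big)=0.
\]
\end{lemma}

\begin{proof}
Let $\lambda_k\to\infty$. By Lemma \ref{l:symbol}, a subsequence of $\psi(\lambda_kt,\lambda_kx)$ converges in $C^\infty_{\rm loc}(\{x>0\})$ to a bounded function $\Psi$. By dominated convergence, $\Psi$ satisfies \eqref{NR} with $G=x^{-2}f(\Psi)$. The integral in Lemma \ref{l:scaling} is scale invariant and convergent, so $\Psi$ is constant on each of the rays $t=\pm x$.

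We claim that $\Psi$ is self-similar. For $\mu>0$, the function $\Psi(\mu t,\mu x)$ satisfies the same integral equations and takes the same values on these rays. Let $Z$ be its difference with $\Psi$, written in the coordinates $u=t-x$, $v=t+x$. Then $Z(0,v)=0$ for $v>0$. The equation with upper signs gives
\[
|\partial_uZ(u,v)|\le\frac C{v-u}\sup_{v'\ge v}|Z(u,v')|.
\]
Fix $v_0>0$ and let $M(u)=\sup_{v\ge v_0}|Z(u,v)|$ for $u<v_0$. We obtain
\[
M(u)\le C\left|\int_0^u\frac{M(u')}{v_0-u'}\,du'\right|,
\]
so $M=0$. Hence $Z=0$ for $t>-x$. By time reversal $Z=0$ for $t<x$ too, which proves the claim.

Thus $\Psi=g(t/x)$, where $g$ is smooth and bounded on all of $\R$. The equation $\pt^2\Psi-\px^2\Psi+x^{-2}f(\Psi)=0$ becomes \eqref{ss}. By Lemma \ref{l:ode}, $\Psi$ equals $0$, $1$ or $-1$ on $\{|t|\le x\}$. The set of limit points of $\psi(0,x)$ as $x\to\infty$ is connected, so this constant does not depend on the sequence. This proves the lemma for $K=0$. The general case follows from Lemma \ref{l:symbol} with $k=1,2$.
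\end{proof}

\subsection{End of the proof of Proposition \ref{p:liouville}}
Let $\cC(t,x)=\{(\tau,\xi):\xi\ge x+|\tau-t|\}$, and define the positive operator
\[
\cI[k](t,x)=\frac12\iint_{\cC(t,x)}k(\tau,\xi)\,d\tau\,d\xi.
\]
For large $x$ we have $|\partial G|\lesssim x^{-3}$, so $\cI[\partial G]$ converges absolutely. The sum and the difference of the equations \eqref{NR} can be written as
\begin{align}
\pt\psi&=\cI[\pt G]=\cI\big[q^2f'(\psi)\pt\psi\big],\label{It}\\
\px\psi&=\cI[\px G]=\cI\big[q^2f'(\psi)\px\psi-2q^3hf(\psi)\big].\label{Ix}
\end{align}
For $k=k(x)$ one has $\cI[k]=\int_x^\infty(\xi-x)k(\xi)\,d\xi$. In particular $q=\cI[q'']$ and $q^2=\cI[(q^2)'']$.

Fix $(t_0,x_0)\in\R^2$ and put $\cC_R=\cC(t_0,x_0)\cap\{x\ge R\}$. This set contains the cone $\cC(t,x)$ of each of its points. We claim that, for $R$ large, there is a continuous function $\omega$ with
\begin{equation}\label{super}
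\omega\ge\tfrac12q\qquad\text{and}\qquad\omega>\cI\big[q^2|f'(\psi)|\,\omega\big]\qquad\text{on }\cC_R.
\end{equation}
By Lemma \ref{l:limit}, $\psi\to c$ and $\partial\psi=o(q)$ at infinity in $\cC(t_0,x_0)$. Changing $\psi$ into $-\psi$ if needed, we may assume $c\in\{0,1\}$.

If $c=0$, take $\omega=q$. Then
\[
\omega-\cI\big[q^2|f'(\psi)|\omega\big]=\cI\big[q^3\big(2-\tfrac53q-|f'(\psi)|\big)\big],
\]
which is positive for $R$ large because $|f'(0)|=1$.

If $c=1$, then $f'(\psi)>0$ on $\cC_R$ for $R$ large. Take
\[
\omega=q+q^2-\tfrac32\px\psi.
\]
By \eqref{Ix} and \eqref{coef}, $\omega-\cI[q^2f'(\psi)\omega]=\cI[k]$, where
\[
k=q^3\big(2-f'(\psi)+3f(\psi)\big)+q^4\left(\tfrac{13}3-f'(\psi)-\tfrac{14}3q\right)-3q^3(1-h)f(\psi).
\]
The leading coefficient has a sign near $\psi=1$, because
\[
2-f'(\psi)+3f(\psi)=3(\psi-1)^2(\psi+1).
\]
Using \eqref{coef2} we get
\[
k\ge q^4\left(\tfrac{13}3-f'(\psi)-2|f(\psi)|-\tfrac{14}3q\right)=q^4\left(\tfrac73+o(1)\right).
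\]
This proves \eqref{super}.

The ratio $|\pt\psi|/\omega$ tends to zero at infinity in $\cC_R$. If its supremum $\kappa$ were positive, it would be attained. But \eqref{It} and \eqref{super} give $|\pt\psi|\le\kappa\,\cI[q^2|f'(\psi)|\omega]<\kappa\omega$ at every point of $\cC_R$. So $\pt\psi=0$ on $\cC_R$.

The rest of $\cC(t_0,x_0)$ is bounded. Let $M(x)$ be the maximum of $|\pt\psi(t,x)|$ over $|t-t_0|\le x-x_0$. By \eqref{It}, $M(x)\le C\int_x^RM$ for $x_0\le x\le R$. Hence $M=0$, and $\pt\psi(t_0,x_0)=0$. \qed

\section{Proof of Theorem \ref{th:main}}\label{s:main}

\subsection{Convergence to a static solution}
We allow the data to vary in the next lemma, since this is needed in Section \ref{s:manifold}.

\begin{lemma}\label{l:compact}
Let $\phi_k$ be solutions whose initial data converge in $\E$, with radiation fields $F_{\pm,k}$. Let $t_k\to\infty$, and assume that $F_{+,k}(t_k+\cdot)\to0$ in $L^2_{\rm loc}$. Then a subsequence of $\phi_k(t_k)$ converges for $d$ to an element of $\cS$.
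\end{lemma}

\begin{proof}
By Lemma \ref{l:gwp}, a subsequence of $\phi_k(t_k+t,x)$ converges locally uniformly on $\R^2$ to a function $\psi$, and $E[\psi(0,\cdot)]<\infty$. Since $q^2U\le2\ein$, Proposition \ref{p:in} and Fatou's lemma give \eqref{pot}.

Write \eqref{pF} and \eqref{m0} for $\phi_k$ at time $t_k+t$. The terms $F_{+,k}(t_k+t-x)$ and $m_k(0,t_k+t+x)$ tend to zero in $L^2_{\rm loc}(\R^2)$. By the uniform tail bound \eqref{ray}, the integral terms converge locally uniformly to the right-hand sides of \eqref{NR}. These are therefore absolutely convergent and continuous. So $\psi\in C^1(\R^2)$ and \eqref{NR} holds. By Proposition \ref{p:liouville}, $\psi$ is a static solution.
\end{proof}

Now let $\phi$ be any finite energy solution. The curve $t\mapsto\phi(t)$ is continuous and relatively compact for $d$, so its set of limit points as $t\to\infty$ is nonempty and connected. Since $F_+\in L^2$, Lemma \ref{l:compact} shows that this set lies in $\cS$. By Theorem \ref{th:static}, $\cS$ is countable. Hence the set is a single point $W$, that is,
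\begin{equation}\label{dconv}
d(\phi(t),W)\to0.
\end{equation}

\subsection{Proof of (ii)}
Let $\rho=\phi-W-\phi_L$, with $\phi_L$ as in \eqref{phiL}. We have $W''=q^2f(W)$ and $W'(\pm\infty)=0$. So \eqref{pF} and \eqref{mF} give
\begin{equation}\label{rho}
(\pt\mp\px)\rho(t,x)=\int_0^\infty\big(q^2f(\phi)-q^2f(W)\big)(t+s,x\pm s)\,ds.
\end{equation}
By \eqref{ray}, the part of the integral where $|x\pm s|\ge R$ is $O(R^{-1/4})$. By \eqref{dconv}, the remaining part tends to zero as $t\to\infty$, uniformly in $x$. Thus $\|\partial\rho(t)\|_{L^\infty}\to0$. Since $\partial\rho(t)$ is bounded in $L^2$, (ii) follows by interpolation.

\subsection{Proof of (i)}
We have $|\phi-W|^2+|\phi-W|^4\lesssim1+U(\phi)$. So the second integral in (i) tends to zero, by \eqref{dconv} and \eqref{in}.

Next, $\partial\phi_L(t)\to0$ in $L^2_{\rm loc}$. By (ii), $\partial(\phi-W)(t)\to0$ in $L^2_{\rm loc}$. The static solution has $\ein=e/2$, and \eqref{in} controls the tails. Hence
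\[
\frac d{dt}\int(t-|x|)_+\,e\,dx=2\int_{|x|<t}\ein\,dx\longrightarrow E[W].
\]
It follows that $\int(1-|x|/t)_+\,e\,dx\to E[W]$. Subtracting the contribution of $|x|\le R$, we obtain
\[
(1-\lambda)\limsup_{t\to\infty}\int_{R<|x|<\lambda t}e\,dx\le\int_{|x|>R}\left(\tfrac12W'^2+q^2U(W)\right)dx.
\]
The right side tends to zero as $R\to\infty$. Together with the local convergence, this proves (i).

\subsection{Proof of (iii)}
A dyadic decomposition and \eqref{tail} give $\Theta(\tau)=o(\tau^{-1/2})$. By \eqref{in},
\begin{equation}\label{inhalf}
\int_{|x|>t/2}\ein(t,x)\,dx=o(t^{-1/2}).
\end{equation}
Fix $\varepsilon>0$. Let $T\to\infty$ and $A=\varepsilon T^{1/2}$. For $4A\le t\le T$ put
\[
\mathcal E(t)=\frac1A\int_A^{2A}\int_{|x|<t-u}e(t,x)\,dx\,du.
\]
By (i) with $\lambda=\frac34$, we have $\mathcal E(4A)\le E[W]+o(1)$. The local energy law gives $\mathcal E'(t)=\frac2A\int_{t-2A<|x|<t-A}\ein\,dx$. By \eqref{inhalf}, $\mathcal E(T)-\mathcal E(4A)=o(T^{1/2})/A=o(1)$. Therefore
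\begin{equation}\label{inner}
\int_{|x|<T-2A}e(T,x)\,dx\le E[W]+o(1).
\end{equation}

We estimate $\partial\rho(T)$ in $L^2$ on three regions. On $|x|<T-2A$, the norm of $\partial(\phi-W)$ tends to zero by \eqref{inner} and local convergence. So does that of $\partial\phi_L$, since $A\to\infty$. On $|x|>T+A$, the norms of $\partial\phi$, $W'$ and $\partial\phi_L$ all tend to zero; for $\partial\phi$ this follows from \eqref{flux}. On the layer $T-2A\le x\le T+A$, the function $(\pt+\px)\rho=m-W'-F_-(T+x)$ tends to zero in $L^2$ by \eqref{inhalf}. There we also have $(\pt-\px)\rho=O(T^{-1/4})$, by \eqref{rho} and \eqref{ray}. The mirror layer is treated in the same way. Altogether
\[
\|\partial\rho(T)\|_{L^2}^2\le CAT^{-1/2}+o(1)=C\varepsilon+o(1),
\]
with $C$ independent of $\varepsilon$. This completes the proof of Theorem \ref{th:main}. \qed

\section{The global stable manifolds}\label{s:manifold}

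\subsection{A no-return lemma}

\begin{lemma}\label{l:return}
Let $\bphi(0)\in\cB(W)$, let $\bphi_k(0)\to\bphi(0)$ in $\E$, and let $t_k\to\infty$.
\begin{enumerate}
\item[(a)] Any limit point $\phi_\infty$ of $\phi_k(t_k)$ for $d$ satisfies $E[\phi_\infty]\le E[W]$.
\item[(b)] If $\bphi_k(0)\in\cB(W)$ for all $k$, then $d(\phi_k(t_k),W)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda_k$ and $\Lambda$ be the functionals of Proposition \ref{p:lyap}, with a common $C_0$. For fixed $T$ we have $\Lambda_k(T)\to\Lambda(T)$. By Theorem \ref{th:main}(i) and \eqref{in}, $\Lambda(T)\to E[W]$ as $T\to\infty$. Lower semicontinuity and monotonicity give $E[\phi_\infty]\le\limsup_k\Lambda_k(t_k)\le\Lambda(T)$ for every $T\ge4$. This proves (a).

In case (b), each $\Lambda_k$ also has limit $E[W]$. By \eqref{lyap},
\[
\limsup_{k\to\infty}\int_T^\infty\left(|F_{+,k}(u)|-Cu^{-1/4}\right)_+^2du\le4\big(\Lambda(T)-E[W]\big).
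\]
Letting $T\to\infty$, we see that $F_{+,k}(s_k+\cdot)\to0$ in $L^2_{\rm loc}$ for every sequence $s_k\to\infty$.

Suppose that $d(\phi_k(t_k),W)>\eta>0$ along a subsequence. Since $\cS$ is countable, we may assume that no element of $\cS$ is at distance exactly $\eta$ from $W$. Fix $T$ such that $d(\phi(t),W)\le\eta/2$ for $t\ge T$. For large $k$ there is a first time $s_k>T$ with $d(\phi_k(s_k),W)=\eta$, and $s_k\to\infty$ by continuous dependence. Lemma \ref{l:compact} then produces an element of $\cS$ at distance $\eta$ from $W$, a contradiction.
\end{proof}

\subsection{Coercivity}
Fix $W\in\cS$ and let $L=L_W$. Its essential spectrum is $[0,\infty)$. Let $-\mu_1^2<-\mu_2^2<\cdots$ be its negative eigenvalues, with $\mu_j>0$. The normalized eigenfunctions $Y_j$ decay exponentially.

If $W=\pm W_n$, there are $n$ such eigenvalues, and we set $N=n$ and $\mu_{N+1}=0$. If $W=0$, there are infinitely many, because $x^2q^2\to1>\frac14$. In that case we take any $N\ge1$.

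\begin{lemma}\label{l:coercive}
Let $W=\pm W_n$. There are $\delta_0,K>0$ such that, if $\|q^{1/2}w\|_{L^\infty}\le\delta_0$ and $E[W+w]\le E[W]$, then
\[
\|w\|_{H_0}\le K\sum_{j\le n}|\langle w,Y_j\rangle|.
\]
\end{lemma}

\begin{proof}
We complete the square as in \cite[Section 6]{AM}:
\begin{equation}\label{expand}
2\big(E[W+w]-E[W]\big)=\int w'^2-\int q^2(1-W^2)w^2+\frac12\int q^2(2W+w)^2w^2.
\end{equation}
If the lemma fails, there are $w_k\ne0$ tending to zero locally uniformly, with $E[W+w_k]\le E[W]$, such that $v_k=w_k/\|w_k\|_{H_0}$ satisfies $\langle v_k,Y_j\rangle\to0$. Along a subsequence, $v_k\to v$ weakly in $H_0$ and locally uniformly. Then $\langle v,Y_j\rangle=0$.

We have $v_k^2\lesssim r$ by \eqref{embed}, and $1-W^2\lesssim q$ by \eqref{Va} below. So $\int q^2(1-W^2)v_k^2$ converges to $\int q^2(1-W^2)v^2$. Divide \eqref{expand} by $\|w_k\|_{H_0}^2$. Lower semicontinuity and Fatou's lemma give $\langle Lv,v\rangle\le0$, so $v=0$ by Theorem \ref{th:static}. Now \eqref{expand} gives $\|v_k'\|_{L^2}\to0$. Since also $v_k(0)\to0$, this contradicts \eqref{embed}.
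\end{proof}

\subsection{A truncated problem}
For $0<\delta<1$ let $\widehat w=\max(-\delta r^{1/2},\min(w,\delta r^{1/2}))$. For $\bw=(w,w_2)\in\cH$ consider
\begin{equation}\label{trunc}
\pt\bw=\cA\bw+\cN(\bw),\qquad\cA\bw=(w_2,-Lw),\qquad\cN(\bw)=\big(0,-q^2(3W\widehat w^2+\widehat w^3)\big).
\end{equation}
This is the equation for $\bphi-(W,0)$ as long as $d(\phi,W)\le\delta$. The map $\cN$ is globally Lipschitz on $\cH$ with constant $C\delta$, and its second component is bounded pointwise by $C\delta^2$. Here and below, constants do not depend on $\delta$.

Define
\[
b_j^\pm=\tfrac12\langle w\pm\mu_j^{-1}w_2,Y_j\rangle,\qquad\Pi\bw=\sum_{j\le N}b_j^+\,(Y_j,\mu_jY_j).
\]
The projection $\Pi$ has rank $N$ and commutes with $e^{t\cA}$. If both components of $\bw$ are orthogonal to $Y_1,\dots,Y_N$, the first component of $e^{t\cA}\bw$ is
\[
w+\frac{\cos(t\sqrt L)-1}L\,Lw+\frac{\sin(t\sqrt L)}{\sqrt L}\,w_2,\qquad Lw\in H^{-1}.
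\]
For such data the spectral theorem gives $\|e^{t\cA}\bw\|_\cH\lesssim(1+t^2)e^{\mu_{N+1}t}\|\bw\|_\cH$ when $t\ge0$. Fix $\gamma\in(\mu_{N+1},\mu_N)$, or $\gamma=1$ if $N=0$. Then, for some $\eta>0$ and all $t\ge0$,
\[
\|e^{t\cA}(1-\Pi)\|\lesssim e^{(\gamma-\eta)t},\qquad\|e^{-t\cA}\Pi\|\lesssim e^{-(\gamma+\eta)t}.
\]

We apply the Lyapunov-Perron method. In the class $\sup_{t\ge0}e^{-\gamma t}\|\bw(t)\|_\cH<\infty$, equation \eqref{trunc} is equivalent to
\[
\bw(t)=e^{t\cA}\beps+\int_0^te^{(t-s)\cA}(1-\Pi)\cN(\bw(s))\,ds-\int_t^\infty e^{(t-s)\cA}\,\Pi\cN(\bw(s))\,ds,
\]
with $\beps=(1-\Pi)\bw(0)$. For small $\delta$ the right side is a contraction in this class, and its fixed point is Lipschitz in $\beps$. So the initial values of these solutions form a graph
\[
\cM=\{\beps+\Gamma(\beps):\beps\in\ker\Pi\},\qquad\Gamma:\ker\Pi\to\operatorname{ran}\Pi\ \text{ Lipschitz}.
\]
The map $\bw\mapsto\bw-\Gamma((1-\Pi)\bw)$ is a bi-Lipschitz bijection of $\E$, and it sends $\cM\cap\E$ onto $\ker\Pi\cap\E$. Thus $\cM\cap\E$ is a closed Lipschitz submanifold of $\E$ of codimension $N$.

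Along \eqref{trunc} we have $\frac d{dt}b_j^\pm=\pm\mu_jb_j^\pm+O(\delta^2)$. For data on $\cM$ and $j\le N$, also $b_j^+=O(e^{\gamma t})$ with $\gamma<\mu_j$. This forces $b_j^+=O(\delta^2)$. Hence
\begin{equation}\label{modes}
|\langle w(t),Y_j\rangle|=|b_j^+(t)+b_j^-(t)|\le e^{-\mu_jt}|b_j^-(0)|+C\delta^2,\qquad j\le N,\ t\ge0.
\end{equation}

\subsection{Proof of Theorem \ref{th:manifold}}
Let $\bphi^*(0)\in\cB(W)$ and let $\delta$ be small. Fix $T$ such that $d(\phi^*(t),W)\le\delta/2$ for $t\ge T$. Put
\[
\cM_T=\{\bphi(0)\in\E:\bphi(T)-(W,0)\in\cM\}.
\]
By Lemma \ref{l:gwp}, this is a closed Lipschitz submanifold of codimension $N$.

\medskip
\noindent{\bf Step 1.} \emph{Near $\bphi^*(0)$ we have $\cB(W)\subset\cM_T$.} By continuous dependence and Lemma \ref{l:return}(b), all data in $\cB(W)$ close enough to $\bphi^*(0)$ satisfy $d(\phi(t),W)\le\delta$ for every $t\ge T$. Then $\bphi(T+\cdot)-(W,0)$ is a bounded solution of \eqref{trunc}, so it starts on $\cM$.

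\medskip
\noindent{\bf Step 2.} \emph{If $W=\pm W_n$, then near $\bphi^*(0)$ we have $\cM_T\subset\cB(W)$.} By Theorem \ref{th:static}, $W$ is isolated in $\cS$ for $d$. Take $\delta\le\delta_0$ smaller than the distance from $W$ to the rest of $\cS$. Suppose that $\bphi_k(0)\in\cM_T\setminus\cB(W)$ converges to $\bphi^*(0)$. By Theorem \ref{th:main}, each $\phi_k$ converges to another static solution. So for large $k$ there is a first time $t_k>T$ with $d(\phi_k(t_k),W)=\delta$, and $t_k\to\infty$.

Let $W+w$ be a limit point of $\phi_k(t_k)$ for $d$. Then $\|q^{1/2}w\|_{L^\infty}=\delta$, and $E[W+w]\le E[W]$ by Lemma \ref{l:return}(a). On $[T,t_k]$ the truncation is inactive, so \eqref{modes} gives $|\langle w,Y_j\rangle|\le C\delta^2$. Now \eqref{embed} and Lemma \ref{l:coercive} give $\delta\le C\delta^2$, which is false for small $\delta$. Steps 1 and 2 prove (i).

\medskip
\noindent{\bf Step 3.} By (i), $\cB(1)$ and $\cB(-1)$ are open, and each of the countably many other sets $\cB(W)$ is nowhere dense. These sets cover $\E$. By Baire's theorem, $\mathcal O=\cB(1)\cup\cB(-1)$ is dense.

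An odd solution has final state $0$ or $\pm W_{2j+1}$. For such $W$, equation \eqref{trunc} preserves oddness, so Steps 1 and 2 apply within the space of odd data. By Sturm's theorem $Y_i$ is odd exactly when $i$ is even. Among odd data, $\cB(\pm W_{2j+1})$ therefore has codimension $j$, and $\cB(0)$ is nowhere dense. Baire's theorem completes the proof of (ii).

\medskip
\noindent{\bf Step 4.} For data in $\mathcal O$ we have $\partial\phi=\partial\phi_L+\partial\rho$, and $\int q^2U(\phi)\to0$ by \eqref{dconv} and \eqref{in}. The function $\partial\rho(t)$ is bounded in $L^2$ and tends to zero in $L^\infty$. It is thus asymptotically orthogonal to all translates of a fixed $L^2$ function, and hence to $\partial\phi_L(t)$. So
\[
\lim_{t\to\infty}\tfrac12\|\partial\rho(t)\|_{L^2}^2=E[\bphi]-\tfrac14\|F_+\|_{L^2}^2-\tfrac14\|F_-\|_{L^2}^2.
\]
The right side is nonnegative on $\mathcal O$. It is upper semicontinuous, because $F_\pm$ depend continuously on the data in $L^2_{\rm loc}$. Its zero set in $\mathcal O$ is therefore a $G_\delta$. Compactly supported data satisfy \eqref{tail}, so this set is dense by Theorem \ref{th:main}(iii). This proves (iii). \qed

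\section{Static solutions and spectral theory}\label{s:static}

Here we prove Theorem \ref{th:static}. We use both variables $x$ and $y$, and denote $\partial_y=r\px$ by a dot. The static equation and its mechanical energy are
\begin{equation}\label{static}
\ddot W=H\dot W+f(W),\qquad P=\tfrac12\dot W^2-U(W),\qquad\dot P=H\dot W^2.
\end{equation}
Recall that $\dot Q=-HQ$ and $\dot H=\frac13Q>0$.

\subsection{First properties}

\begin{lemma}\label{l:basic}
Let $W\in\cS$ be nonconstant. Then $|W|<1$, and at each end $(W,\dot W)$ tends to $(1,0)$ or $(-1,0)$. The function $W$ has a finite number $n\ge1$ of zeros, and $W'$ has exactly $n-1$ zeros.
\end{lemma}

\begin{proof}
Where $W>1$, it is strictly convex in $x$. If this happened at some point, $W$ would grow at least linearly in one direction, contradicting $W'\in L^2$. So $|W|\le1$, and $|W|<1$ by uniqueness for \eqref{static}.

Integrating $W''=q^2f(W)$ from infinity gives $|W'|\lesssim q$. So $\dot W$ is bounded, and by \eqref{static} so are $P$ and the higher $y$-derivatives of $W$. Hence $\dot W\in L^2(dy)$, and $\dot W$, $\ddot W$ and $f(W)$ tend to zero at both ends. If $W\to0$ at $+\infty$, then on $y>0$ the function $P$ increases to $-\frac14$, while $P\ge-\frac14$. This forces $W\equiv0$. The same holds at $-\infty$. So the limits are $\pm1$, and the zeros, being simple, are finite in number.

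On each nodal interval $|W|$ is positive and strictly concave in $x$. So this interval is not $\R$. It contains exactly one critical point if it is bounded, and none otherwise.
\end{proof}

\subsection{The number of negative eigenvalues}
For $W=\pm1$ the form of $L=L_W$ is clearly positive. Let $W$ be as in Lemma \ref{l:basic}, with $n$ zeros.

The lower bound is the argument of \cite{BK}. Differentiating \eqref{static} shows that $Z=\dot W\in H_0$ satisfies $LZ=-\frac13q^3Z$. Let $Z_1,\dots,Z_n$ be the restrictions of $Z$ to its $n$ nodal intervals, extended by zero. Then $\langle LZ_i,Z_i\rangle=-\frac13\int q^3Z_i^2<0$, so the form is negative definite on their span. As $H^1$ is dense in $H_0$, the operator $L$ has at least $n$ negative eigenvalues.

For the upper bound we use $\widetilde L=-\px^2+q^2(W^2-1)$, which was introduced for $n=1$ in \cite{AM}. It satisfies $\widetilde LW=0$. If $w\in C_c^\infty$ is supported away from the zeros of $W$, then
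\[
\langle\widetilde Lw,w\rangle=\int W^2\big((w/W)'\big)^2\ge0.
\]
By density, $\langle\widetilde Lw,w\rangle\ge0$ for all $w\in H_0$ vanishing at these $n$ zeros. For such $w\ne0$,
\[
\langle Lw,w\rangle\ge2\int q^2W^2w^2>0.
\]
So there is no subspace of $H_0$ of dimension $n+1$ on which the form is nonpositive. In particular there are exactly $n$ negative eigenvalues. If $w\ne0$ were orthogonal to $Y_1,\dots,Y_n$ with $\langle Lw,w\rangle\le0$, then $w,Y_1,\dots,Y_n$ would span such a subspace. This proves the spectral part of Theorem \ref{th:static}.

\subsection{Monotonicity of the shooting curve}
With $\xi=e^{-y}$, equation \eqref{static} becomes an analytic autonomous system for $(W,\dot W,\xi)$. Its linearization at $(1,0,0)$ is diagonalizable, with eigenvalues $2,-1,-1$. On the stable manifold the linear part is $-\mathrm{Id}$, so the flow there is analytically linearizable by Poincar\'e's theorem. Therefore the solutions with $(W,\dot W)\to(1,0)$ at $+\infty$ are exactly
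\begin{equation}\label{Va}
V_a(y)=\Phi(ae^{-y},e^{-y})=1-ae^{-y}+O(e^{-2y}),\qquad a\in\R,
\end{equation}
for large $y$, where $\Phi$ is analytic near the origin and $V_0\equiv1$.

Let $a>0$ and $V=V_a$. For $y\ge0$ the energy $P$ increases strictly to $0$, so $P<0$ and $V$ cannot reach $\pm1$. Hence $V$ extends to $[0,\infty)$, with $|V|<1$. Put $v=-\partial_aV_a=e^{-y}+O(e^{-2y})$ and
\[
D=Q(\dot V^2-V\ddot V),\qquad A=Q(\dot Vv-V\dot v),\qquad B=Q(\dot V\dot v-\ddot Vv).
\]

\begin{lemma}\label{l:wronskians}
The functions $D$, $A$ and $B$ are positive on $[0,\infty)$.
\end{lemma}

\begin{proof}
The functions $V$, $v$ and $\dot V$ solve equations of the form $\partial_y(Q\dot w)=Qcw$. The coefficient $c$ is $V^2-1$, $3V^2-1$ and $3V^2-1+\dot H$, respectively. Hence
\[
\dot D=-QV\dot V(2V^2+\dot H),\qquad\dot A=-2QV^3v,\qquad\dot B=-Q\dot H\dot Vv.
\]
For large $y$ these derivatives are negative, and $D,A,B$ tend to zero. So all three are positive for large $y$.

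At $y=0$, and at any critical point of $D$, we have $HV\dot V=0$. At such a point \eqref{static} gives $D=Q(\dot V^2+V^2(1-V^2))>0$. So the minimum of $D$ over any long interval $[0,y_1]$ is positive.

Finally $\dot VA+VB=Dv$. Eliminating $v$, we find
\[
-\dot A=\frac{2Q}D\big(V^3\dot VA+V^4B\big),\qquad-\dot B=\frac{Q\dot H}D\big(\dot V^2A+V\dot VB\big).
\]
The off-diagonal coefficients of this linear system are nonnegative. So $A$ and $B$ stay positive as $y$ decreases.
\end{proof}

\subsection{End of the proof of Theorem \ref{th:static}}
Write $(V_a,\dot V_a)=\varrho\,(\cos\theta_a,\sin\theta_a)$ with $\theta_a(+\infty)=0$, and let $P_a$ be the energy of $V_a$. At $y=0$ we have $\ddot V=f(V)$. Lemma \ref{l:wronskians} gives, for $a>0$ and $y\ge0$,
\begin{equation}\label{mono}
\dot\theta_a=-\frac D{Q\varrho^2}<0,\qquad\partial_a\theta_a=\frac A{Q\varrho^2}>0,\qquad\partial_aP_a(0)=-\frac{B(0)}{Q(0)}<0.
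\end{equation}

As $a\to0$, we have $\theta_a(0)\to0$. As $a\to\infty$, \eqref{Va} shows that $V_a(\cdot+\log a)$ converges, in $C^1([y_0,\infty))$ for each $y_0$, to the solution $V_*=1-e^{-y}+\cdots$ of $\ddot V_*=\dot V_*+f(V_*)$. The energy of $V_*$ is negative and strictly increasing, and $|V_*|<1$. By LaSalle's principle, $(V_*,\dot V_*)\to(0,0)$ as $y\to-\infty$. This equilibrium is a focus. So, as $y\to-\infty$, the angle of $V_*$ tends to $+\infty$ and its energy tends to $-\frac14$. Since $\theta_a$ and $P_a$ are monotone in $y\ge0$, it follows that
\begin{equation}\label{largea}
\theta_a(0)\to+\infty\qquad\text{and}\qquad P_a(0)\to-\tfrac14\qquad\text{as }a\to\infty.
\end{equation}

For each $n\ge1$ there is thus a unique $a_n>0$ with $\theta_{a_n}(0)=n\pi/2$, and $a_n\to\infty$. Extend $V_{a_n}$ to $\R$ as an even function if $n$ is even, and as an odd function if $n$ is odd. This gives $W_n\in\cS$, which has exactly $n$ zeros by \eqref{mono}. By \eqref{largea}, $(W_n,\dot W_n)(0)\to(0,0)$. So $W_n\to0$ locally uniformly.

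Conversely, let $W\in\cS$ be nonconstant. After a change of sign, $W(+\infty)=1$. By Lemma \ref{l:basic} there are $a,b>0$ such that $W(y)=V_a(y)$ and $W(-y)=\pm V_b(y)$ for $y\ge0$. Then $P_a(0)=P_b(0)$, so $a=b$ by \eqref{mono}. Hence $W$ is even or odd, and $\theta_a(0)$ is a positive multiple of $\pi/2$. Therefore $W=W_n$ for some $n\ge1$. \qed

\end{document}
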